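\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\One}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\white}{\mathrm{white}}

\begin{document}

\title{Which motions extend to a type $II$ Arveson system?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An automorphism of a type $II_N$ Arveson system induces a motion of $\C^N$. For Warren's noise, Tsirelson showed that only shifts arise. We find the whole automorphism group of that system: it is the Heisenberg group times a circle. We then determine which groups of motions arise in general. For $1\le N<\infty$ they are exactly the Polishable ones; for $N=\infty$ this is false. On the way we answer a question of Kechris: every Polish group is a quotient of a closed subgroup of the unitary group of $\ell_2$.
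\end{abstract}

\section*{Introduction}

\noindent
\parbox[t]{6.4cm}{\small\textit{\dots as yet we lack a clear understanding of how to assemble $E$ out of its type I part $E_I$ and perhaps other data.}\\ \mbox{}\hfill W.~Arveson \cite{Ar2}}\hfill
\parbox[t]{6.4cm}{\small\textit{Is every separable metrizable topological group a topological factor-group of a suitable topological subgroup of $U_\infty$?}\\ \mbox{}\hfill S.~Gao, V.~Pestov \cite{GP}}

\bigskip

Each automorphism of an Arveson system $E$ of type $II_N$ preserves the classical part and so determines a motion of $\C^N$. These motions form a group $G(E)$. For Warren's noise of splitting \cite{Wa}, Tsirelson \cite{Ts06} proved that $G(E)$ is the group of shifts of the plane. He also constructed a noise for which imaginary shifts extend and nonzero real shifts do not \cite{Ts08}. Markiewicz and Powers \cite{MP} gave type $II_1$ examples whose automorphisms are not $2$-fold transitive on units. Entire automorphism groups (gauge groups) have been computed for some systems of index zero \cite{APP,JM}.

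We strengthen the theorem of \cite{Ts06} in two ways. First, we list all automorphisms of Warren's system (Theorem \ref{warren}). Second, we find all possible groups $G(E)$ for finite $N$ (Theorem \ref{main}). They are the \emph{Polishable} groups of motions, that is, those admitting a Polish group topology at least as fine as the usual one. All closed groups and all countable groups of motions are Polishable. For instance, there is a type $II_1$ system to which only the identity motion extends. There is another to which exactly the rotations about $0$ by multiples of $2\pi/3$ extend, and a third to which all rotations about $0$ extend, but no nonzero shift. For $N=\infty$ the last example has no counterpart (Theorem \ref{infinite}), and we do not characterize the groups $G(E)$ in that case.

To reach every Polishable group we prove that every Polish group is a quotient of a closed subgroup of the unitary group (Theorem \ref{cover}). This was asked by Kechris (see \cite{PU}) and, to our knowledge, has remained open. Gao and Pestov \cite{GP} settled the abelian case. Ding \cite{Di} completed a free group to a Polish group that maps onto all Polish groups; our group is a different completion of a free group. The idea of obstructing an automorphism by an infinite tensor product concentrated at one point comes from the toy models of \cite{Ts08}. The use of projections that locate the nonclassical part in time goes back to Tsirelson and Liebscher \cite{Ts04,Li}.

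\section{Automorphisms of the classical part}\label{s1}

We recall some of Arveson's theory \cite[Sect.~3.6, 3.8]{Ar}. Let $K$ be a Hilbert space of dimension $N\in\{1,2,\dots,\infty\}$. The type $I_N$ system consists of the symmetric Fock spaces $F_t$ over $L_2((0,t);K)$, with vacuum vectors $o_t$. Let $M$ be the group of motions $mz=Uz+\xi$ of $K$ ($U$ unitary, $\xi\in K$), with the topology of pointwise convergence. Put
\[
\theta^m_t=W(\xi\One_{(0,t)})\Exp(U),
\]
where $W(f)=\exp(a^*(f)-a(f))$ is the Weyl operator and $\Exp(U)$ is the second quantization of $U$. For the shift by $\xi$ we write $\theta^\xi$. Every automorphism of $F$ equals $e^{i\lambda t}\theta^m_t$ for unique $\lambda\in\R$ and $m\in M$; we call $m$ its motion. The map $m\mapsto\theta^m_t$ is strongly continuous and multiplicative up to phases. Every unit is $e^{at}u^z_t$, where $a\in\C$, $z\in K$ and $u_t^z=\theta^z_to_t$, and
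\begin{equation}\label{units}
|\ip{\theta^m_tu^z_t}{u^z_t}|=\exp\bigl(-\tfrac12t|mz-z|^2\bigr).
\end{equation}

For $E$ of type $II_N$ we identify the classical part with $F$. Then $G(E)\subset M$ is the group of motions of the restrictions to $F$ of the automorphisms of $E$.

\begin{lemma}\label{polish}
The gauge group of $E$ has a Polish group topology in which the maps $\theta\mapsto\theta_t$ are strongly continuous and the homomorphism to $M$ is continuous. In particular, $G(E)$ is Polishable.
\end{lemma}

\begin{proof}
By \cite[Sect.~4.10]{Ar}, $E$ is the product system of an $E_0$-semigroup $\alpha$ on some $B(H)$; thus $H=E_t\otimes H$. The automorphisms $\theta$ correspond to the strongly continuous unitary cocycles $\theta_t\otimes1\in\alpha_t(B(H))'$ \cite{Ar,Ar2}. These form a closed subgroup of the Polish group of continuous maps $[0,\infty)\to U(H)$. The homomorphism to $M$ is continuous by \eqref{units}. The quotient by its kernel is a Polish group mapped continuously and bijectively onto $G(E)$.
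\end{proof}

For unit vectors $a,b$ let $\dist(a,b)=\min_{c\in\T}\|a-cb\|$, so that $\dist^2(a,b)=2-2|\ip ab|$. For sequences of unit vectors we write
\[
(a_k)\sim(b_k)\quad\text{if}\quad\sum_k\dist^2(a_k,b_k)<\infty .
\]
This is an equivalence relation. By \eqref{units},
\begin{equation}\label{vac}
\dist^2(\theta^m_to_t,o_t)\le t|\xi|^2 .
\end{equation}

\section{The gauge group of Warren's noise}\label{s2}

Warren's noise attaches independent fair signs to the local minimizers of a Brownian path $\omega=(B_s)$. Expanding in products of signs, we view its Hilbert space $H_t$ as the $L_2$ space of pairs $(C,\omega)$, where $C$ is a finite set of local minimizers of $\omega$ in $(0,t)$. The measure is Wiener measure in $\omega$ and counting measure in $C$. The classical part $H^\white_t=F_t$ (with $N=1$) corresponds to $C=\emptyset$; see \cite[Sect.~3]{Ts06}.

Let $\tau_I$ be the minimizer of $B$ on an interval $I$. Its law is equivalent to Lebesgue measure on $I$, and every local minimizer is $\tau_I$ for some rational $I$. Given $\tau_I=s$, the processes $B_{s+h}-B_s$ and $B_{s-h}-B_s$ are independent Brownian meanders \cite{De}. The law of a meander is absolutely continuous with respect to that of the three-dimensional Bessel process \cite{Im}. We use two consequences.
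\begin{itemize}
\item[(i)] Given $\tau_I=s$, the joint germ $\sigma$-field of the two processes at $h=0$ is trivial, by Blumenthal's law.
\item[(ii)] $(B_{\tau_I\pm h}-B_{\tau_I})/h\to\infty$ as $h\downarrow0$, by time inversion and transience of the Bessel process.
\end{itemize}
By (ii) and the Cameron--Martin theorem, adding a linear drift almost surely leaves the set of local minimizers unchanged. So the usual formulas for imaginary and real shifts,
\[
f\mapsto e^{i\lambda B_t}f(C,\omega),\qquad f\mapsto e^{\lambda B_t-\lambda^2t}f(C,\omega-2\lambda\,\mathrm{id}),
\]
define automorphisms of $(H_t)$ that obey the Weyl relations. Together with the scalars $e^{i\lambda t}$ they generate a copy $\mathcal H$ of the three-dimensional Heisenberg group. For $c\in\T$, multiplication by $c^{|C|}$ is an automorphism commuting with $\mathcal H$.

\begin{theorem}\label{warren}
Every automorphism of $(H_t)$ is, in a unique way, the product of an element of $\mathcal H$ and a multiplication by $c^{|C|}$. Thus the gauge group is $\mathcal H\times\T$.
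\end{theorem}

\begin{proof}
Uniqueness is clear. By \cite[Th.~4.1]{Ts06}, no nontrivial rotation about $0$ extends to $(H_t)$. Since all shifts extend, the motion of any automorphism $\theta$ is a shift. Multiplying by an element of $\mathcal H$, we may assume that $\theta$ is the identity on $H^\white$.

Let $I=(a,b)\subset(0,t)$. As $\theta_t=\theta_a\otimes\theta_{b-a}\otimes\theta_{t-b}$, the operator $\theta_t$ commutes with multiplication by $\One_{\{C\cap I=\emptyset\}}\,g(B_b-B_a)$ for every bounded Borel $g$. Countably many of these functions separate the pairs $(C,\omega)$: they determine $C$, then the increments of $\omega$ off $C$, and then $\omega$ by continuity. So they generate a maximal abelian algebra, and $\theta_t$ is multiplication by a function of modulus one.

Denote by $c_I(C,\omega)$ the corresponding function for an interval $I$. It depends only on $C\subset I$ and the increments of $\omega$ in $I$, and it is stationary under time shifts. It equals $1$ for $C=\emptyset$ and is multiplicative over partitions of $I$. In particular, for $J\subset I$,
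\begin{equation}\label{local}
c_I(\{\tau\},\omega)=c_J(\{\tau\},\omega)\quad\text{for almost all pairs with }\tau\in J .
\end{equation}
Apply this to all rational $J$. For almost every $s$, conditionally on $\tau_I=s$, the variable $c_I(\{\tau_I\},\omega)$ is then measurable with respect to the germ at $s$. By (i) it equals $f_I(\tau_I)$ for a nonrandom function $f_I$.

If $\tau_I\in J\subset I$, then $\tau_J=\tau_I$. Hence \eqref{local} gives $f_I=f_J$ almost everywhere on $J$. The functions $f_I$ therefore glue to one function, which by stationarity is almost everywhere a constant $c$. By \eqref{local} again, $c_I(\{\tau\},\omega)=c$ for all local minimizers $\tau\in I$. Separating the points of $C$ by a partition, we get $c_I(C,\omega)=c^{|C|}$.
\end{proof}

The zero--one argument above is akin to the minimality of the set of local minimizers, proved by Vidmar and Warren \cite{VW}.

\section{An inequality related to free groups}\label{s3}

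Let $\Phi$ be the free group on $X=\{x_{j,i}:j\ge0,\ i\ge1\}$, and put $X_j=\{x_{j,i}:i\ge1\}$. A \emph{letter} $y=x_{j,i}^{\pm1}$ has \emph{level} $j(y)=j$ and \emph{weight} $|y|=i+j$. For $w\in\Phi$ let $|w|$ be the total weight of the reduced word. Only finitely many $w$ satisfy $|w|<j$, and all their letters have level less than $j$.

For $n\ge0$ let $\Phi_n$ be the subgroup generated by all $gyg^{-1}$, where $g\in\Phi$ and $y$ is a letter with $j(y)>n+|g|$. These subgroups decrease, and
\begin{equation}\label{conj}
g\,\Phi_{n+|g|}\,g^{-1}\subset\Phi_n .
\end{equation}

Let $T_n$ be the rooted tree of reduced words $z_1\dots z_r$ such that $j(z_a)\le n+|z_1\dots z_{a-1}|$ for all $a$. A letter $z$ acts on $v\in T_n$ as follows. If $j(z)>n+|v|$, then $v$ stays fixed: the step is \emph{idle}. Otherwise $v$ moves to the reduced form of $vz$: the step is \emph{outward} or \emph{inward}. The letters $z$ and $z^{-1}$ act by mutually inverse maps, so we get a right action of $\Phi$ on $T_n$. Let $r_n(w)$ be the image of the root under $w$.

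Since $|r_n(g)|\le|g|$, the generators of $\Phi_n$ fix the root. Conversely, $w\,r_n(w)^{-1}$ is the product of the elements $vzv^{-1}\in\Phi_n$ over the idle steps of the walk along $w$. So $\Phi_n$ is the stabilizer of the root, and $r_n(w)$ is the unique element of $T_n$ in $\Phi_nw$. Each $w$ lies in $T_n$ for large $n$, whence $\bigcap_n\Phi_n=\{1\}$.

For $x\in X$ put $n(x)=j(x)+|x|$. We use the Fox derivative \cite{Fo}
\[
\partial_x:\Phi\to\mathbb Z[\Phi/\Phi_{n(x)}],\qquad\partial_x(gh)=\partial_xg+g\,\partial_xh .
\]
Here $\partial_xx$ is the coset $\Phi_{n(x)}$, and $\partial_xx'=0$ for the other $x'\in X$. Put
\[
\ell_x(w)=\|\partial_xw\|_1,\qquad\ell(w)=\sum_{x\in X}2^{-j(x)}\ell_x(w),
\]
where $\|\cdot\|_1$ is the sum of the absolute values of the coefficients. Then
\begin{equation}\label{l1}
\ell_x(w^{-1}w')=\|\partial_xw'-\partial_xw\|_1 ,
\end{equation}
so $\ell_x$ is symmetric and subadditive.

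Moreover, $\ell_x$ vanishes on $\Phi_{n(x)}$. Indeed, for a generator $gyg^{-1}$ we have $y\ne x^{\pm1}$, so $\partial_x(gyg^{-1})=(1-gyg^{-1})\partial_xg$. Now $\partial_xg$ is supported on the cosets $s\Phi_{n(x)}$ with $s$ a prefix of $g$. These cosets are fixed by $gyg^{-1}$, because $|s^{-1}g|\le|g|$.

\begin{theorem}\label{ineq}
For all $w\in\Phi$ and $n\ge0$ there is a factorization
\[
w=q_1\dots q_k\,r_n(w),\qquad q_i=g_iy_ig_i^{-1},
\]
with letters $y_i$ and $|g_i|<j(y_i)$, such that for every $x\in X$
\[
\#\{i:y_i=x^{\pm1}\}+\ell_x(r_n(w))\le\ell_x(w).
\]
\end{theorem}

We delete letters from $w$ one at a time, in a suitable order. Let $w=z_1\dots z_r$ be reduced and nonempty, and put
\[
s_a=z_1\dots z_a,\qquad p(a)=j(z_a)-|s_{a-1}| .
\]
Fix a position $c$ at which $p$ is maximal.

\begin{lemma}\label{idle}
Let $a<b$ and suppose that $u=z_{a+1}\dots z_b$ belongs to $\Phi_\nu$. Then

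(a) $p(c)>\nu-|s_a|$;

(b) if $a<c\le b$, then $u$ with $z_c$ deleted also belongs to $\Phi_\nu$.
\end{lemma}

\begin{proof}
The walk along $u$ in $T_\nu$ starts and ends at the root. As $u$ is reduced, an outward step is never followed immediately by an inward step.

(a) The walk must therefore have an idle step. The first one, at position $k$ say, is made at the vertex $z_{a+1}\dots z_{k-1}$. So $j(z_k)>\nu+|s_{k-1}|-|s_a|$, that is, $p(k)>\nu-|s_a|$.

(b) It suffices to show that step $c$ is idle. Suppose it is not, and let it start at $v$; thus $j(z_c)\le\nu+|v|$.

If the step is outward, the walk continues outward until an idle step $k>c$, made at the vertex $vz_c\dots z_{k-1}$. Then
\[
j(z_k)>\nu+|v|+|s_{k-1}|-|s_{c-1}|\ge j(z_c)+|s_{k-1}|-|s_{c-1}| ,
\]
so $p(k)>p(c)$.

If the step is inward, follow the walk backward in time. The preceding steps are inward until we meet an idle step $k<c$, made at a vertex of weight at least $|v|$. Then $j(z_k)>\nu+|v|\ge j(z_c)$ and $|s_{k-1}|\le|s_{c-1}|$, so again $p(k)>p(c)$. Both cases contradict the choice of $c$.
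\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
We use induction on the length of $w$. If $w=1$ or $p(c)\le n$, then $w\in T_n$ and there is nothing to prove. Otherwise $w=qw'$, where $q=s_{c-1}z_cs_{c-1}^{-1}$ and $w'$ is $w$ with $z_c$ deleted. Here $j(z_c)>n+|s_{c-1}|$, so $q$ has the required form, $q\in\Phi_n$, and $r_n(w')=r_n(w)$. It remains to show that $\ell_x(w')\le\ell_x(w)$ for all $x$, and that $\ell_x(w')\le\ell_x(w)-1$ if $z_c=x^{\pm1}$.

Fix $x$ and put $\nu=n(x)$. An occurrence $z_a=x$ contributes $s_{a-1}\Phi_\nu$ to $\partial_xw$; call $a-1$ its \emph{anchor}. An occurrence $z_a=x^{-1}$ contributes $-s_a\Phi_\nu$, and its anchor is $a$. Distinct occurrences have distinct anchors, since $w$ is reduced. Group the occurrences into classes according to the coset. Two occurrences are in the same class if and only if the subword between their anchors lies in $\Phi_\nu$. Thus $\ell_x(w)$ is the sum, over the classes, of the absolute value of the sum of the signs. The last two statements also hold for the possibly unreduced word $w'$.

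By Lemma \ref{idle}(b), occurrences other than $z_c$ that share a class in $w$ still share a class in $w'$. Merging classes cannot increase the sum. So we are done if $z_c\ne x^{\pm1}$.

If $z_c=x^{\pm1}$, it suffices to show that $z_c$ is alone in its class. If it were not, some nonempty subword $z_{a+1}\dots z_b$ with $a\le c$ would lie in $\Phi_\nu$. Lemma \ref{idle}(a) would then give
\[
p(c)>\nu-|s_c|=j(x)+|x|-|s_c|=p(c). \qedhere
\]
\end{proof}

\section{A unitary group that covers all Polish groups}\label{s4}

The group $\Phi$ acts faithfully on the countable set $S=\bigsqcup_n\Phi/\Phi_n$. Let $\Lambda$ be its closure in the Polish group of all permutations of $S$. The stabilizer $\Lambda_n$ of the point $\Phi_n$ is open and is the closure of $\Phi_n$. By \eqref{conj}, the subgroups $\Lambda_n$ form a base of neighbourhoods of $1$.

The maps $\partial_x$, $\ell_x$ and $r_n$ extend to locally constant maps on $\Lambda$. Formula \eqref{l1} persists, and $r_n(\gamma)\in\Lambda_n\gamma$. Theorem \ref{ineq}, applied to some $w\in\Phi$ close to $\gamma$, gives
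\begin{equation}\label{mono}
\ell_x(r_n(\gamma))\le\ell_x(\gamma).
\end{equation}
Define the subgroup
\[
\Gamma=\Bigl\{\gamma\in\Lambda:\ \ell(\gamma)=\sum_x2^{-j(x)}\ell_x(\gamma)<\infty\Bigr\}.
\]
The function $\exp(-\|\cdot\|_1)$ is positive definite on any $\ell_1$ space. So by \eqref{l1}, the functions $\exp(-2^{-j(x)}\ell_x)$ on $\Lambda$ and $e^{-\ell}$ on $\Gamma$ are positive definite. Let $\sigma$ be the direct sum of the representation of $\Gamma$ on $\ell_2(S)$ and the cyclic representation defined by $e^{-\ell}$. We give $\Gamma$ the strong operator topology induced by $\sigma$.

\begin{lemma}\label{Gamma}
A net $\gamma_i$ tends to $1$ in $\Gamma$ if and only if $\gamma_i\to1$ in $\Lambda$ and $\ell(\gamma_i)\to0$. For each $\gamma\in\Gamma$ we have $r_n(\gamma)\to\gamma$ in $\Gamma$. The group $\sigma(\Gamma)$ is closed in the unitary group of a separable Hilbert space.
\end{lemma}

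\begin{proof}
The two conditions are clearly necessary. Suppose they hold, and let $\beta\in\Gamma$. For each $x$, the number $\ell_x(\beta^{-1}\gamma_i\beta)$ is eventually $0$, and it never exceeds $\ell_x(\gamma_i)+2\ell_x(\beta)$. Hence $\ell(\beta^{-1}\gamma_i\beta)\to0$, which gives $\sigma(\gamma_i)\to1$.

Next, $r_n(\gamma)\to\gamma$ in $\Lambda$, and $\ell_x(\gamma^{-1}r_n(\gamma))\le2\ell_x(\gamma)$ by \eqref{mono}. Dominated convergence gives $\ell(\gamma^{-1}r_n(\gamma))\to0$. So $\Phi$ is dense in $\Gamma$, and the space of $\sigma$ is separable.

Finally, let a sequence $\sigma(\gamma_i)$ converge to a unitary operator. Then $\gamma_i$ converges in $\Lambda$ to some $\gamma$, and $\ell(\gamma_i^{-1}\gamma_{i'})\to0$ as $i,i'\to\infty$. Fatou's lemma gives $\ell(\gamma_i^{-1}\gamma)\to0$. Thus $\gamma\in\Gamma$ and $\gamma_i\to\gamma$ in $\Gamma$.
\end{proof}

\begin{theorem}\label{cover}
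Every Polish group $G$ is a topological quotient of $\Gamma$, hence of a closed subgroup of $U(\ell_2)$. Given neighbourhoods $O_1,O_2,\dots$ of $1$ in $G$, the quotient homomorphism $\rho$ can be chosen so that
\begin{equation}\label{small}
\rho(gyg^{-1})\in O_{j(y)}\quad\text{for all letters $y$ and all $g\in\Phi$ with }|g|<j(y).
\end{equation}
\end{theorem}

\begin{proof}
Take a compatible left-invariant metric $d$ on $G$; then $d(\cdot,1)$ is subadditive. We may assume that $d(\cdot,1)\le2^{-j}$ on $O_j$. Let $\rho$ map $X_0$ onto a dense subset of $G$. Suppose that $\rho$ is defined on the levels below $j$. Choose a symmetric open neighbourhood $O'_j$ of $1$ such that $\rho(g)O'_j\rho(g)^{-1}\subset O_j$ for the finitely many $g$ with $|g|<j$. Let $\rho$ map $X_j$ onto a dense subset of $O'_j$. This defines $\rho:\Phi\to G$ satisfying \eqref{small}.

For $w\in\Phi_0$ we have $r_0(w)=1$, so Theorem \ref{ineq} gives
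\[
d(\rho(w),1)\le\sum_i2^{-j(y_i)}\le\ell(w).
\]
Thus $\rho$ is continuous in the topology of $\Gamma$. A Polish group is complete in its two-sided uniformity, so $\rho$ extends to a continuous homomorphism $\Gamma\to G$ with dense image.

If $y\in X_j$ and $j\ge1$, then $y\in\Phi_{j-1}$ and $\ell(y)=2^{-j}$. Hence every neighbourhood of $1$ in $\Gamma$ contains some $X_j$, and the closure of its image contains $O'_j$. Consequently, for each open $\mathcal U\subset\Gamma$, the interior $\hat{\mathcal U}$ of $\overline{\rho(\mathcal U)}$ contains $\rho(\mathcal U)$.

Surjectivity now follows by the usual category argument. Fix a complete metric on $\Gamma$ and a countable base containing $\Gamma$. For a basic $\mathcal U$ and $n\ge1$, consider the basic sets $\mathcal U'$ of diameter less than $1/n$ with closure in $\mathcal U$. The union of their sets $\hat{\mathcal U}'$ is open and dense in $\hat{\mathcal U}$. So for each $h\in G$ outside a meagre set there are basic sets $\mathcal U_n$, shrinking to a point $\gamma$, with $h\in\hat{\mathcal U}_n$ for all $n$. Then $h=\rho(\gamma)$. The subgroup $\rho(\Gamma)$ is thus comeagre, so it equals $G$. By the open mapping theorem for Polish groups, $\rho$ is open.
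\end{proof}

Let $\kappa_k:\Phi\to\Phi$ be the homomorphism that deletes all letters of level greater than $k$. It is trivial on $\Phi_k$, so it extends to a locally constant homomorphism $\Lambda\to\Phi$. For $N<\infty$ we regard $M$ as a group of $(N+1)\times(N+1)$ matrices, with the operator norm.

\begin{lemma}\label{rate}
Let $N<\infty$, let $G\subset M$ be Polishable, and let $1\ge\delta_k\downarrow0$. There is a homomorphism $\rho$ of $\Gamma$ onto $G$ such that, for each $\gamma\in\Gamma$,
\[
\|\rho(\gamma)-\rho(\kappa_k\gamma)\|=O(\delta_k)\quad\text{as }k\to\infty .
\]
\end{lemma}

\begin{proof}
Apply Theorem \ref{cover} to $G$ with its Polish topology and $O_j=\{h\in G:\|h-1\|\le2^{-j}\delta_j\}$. Let $k$ be so large that $\kappa_k$ fixes $r_0(\gamma)$, and let $w=r_n(\gamma)$ with $n\ge k$. Then $\kappa_kw=\kappa_k\gamma$.

Theorem \ref{ineq} and \eqref{mono} give $w=(\prod_iq_i)\,r_0(\gamma)$ with $\sum_i2^{-j(y_i)}\le\ell(\gamma)$. The map $\kappa_k$ fixes $q_i$ if $j(y_i)\le k$ and sends it to $1$ otherwise. The numbers $\|\rho(q_i)-1\|$ have sum at most $\ell(\gamma)$, and those with $j(y_i)>k$ have sum at most $\delta_k\ell(\gamma)$. Hence
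\[
\|\rho(w)-\rho(\kappa_k\gamma)\|\le\delta_k\,\ell(\gamma)\,e^{\ell(\gamma)}\|\rho(r_0(\gamma))\| .
\]
Let $n\to\infty$.
\end{proof}

\section{Extensions by marked points}\label{s5}

Let $E$ be an Arveson system, and let $\psi=(\psi_k)_{k\ge1}$ be a sequence of unit vectors $\psi_k\in E_{2^{-k}}$. We place $\psi_k$ on the \emph{cell} $I_k=(2^{-k},2^{-k+1})$. For $k\ge0$ let
\[
D^\psi_{2^{-k}}=\dots\otimes E_{2^{-k-2}}\otimes E_{2^{-k-1}}
\]
be the infinite tensor product with reference vectors $\psi_i$. For $t>2^{-k}$ put $D^\psi_t=D^\psi_{2^{-k}}\otimes E_{t-2^{-k}}$. These definitions are consistent. They give a Borel field of Hilbert spaces with an associative Borel multiplication $D^\psi_s\otimes E_t=D^\psi_{s+t}$.

Let $D=\bigoplus_iD^{\psi^i}$ be a countable direct sum of such fields, with repetitions allowed. For an automorphism $\theta$ of $E$, a \emph{$\theta$-map} between two such fields is a Borel family of unitary operators $R_t$ with $R_{s+t}=R_s\otimes\theta_t$. Write $\theta\psi=(\theta_{2^{-k}}\psi_k)_k$.

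The algebra $\mathcal B=\bigcup_kB(E_{2^{-k}}\otimes\dots\otimes E_{2^{-1}})$ acts irreducibly on $D^\psi_1$. The representations given by $\psi$ and $\psi'$ are equivalent if and only if $\psi\sim\psi'$ \cite{vN}. We need two consequences.
\begin{itemize}
\item[(A)] If $\theta\psi\sim\psi'$, then the tensor product of the operators $\theta_{2^{-k}}$, taken with suitable phases, defines a $\theta$-map from $D^\psi$ to $D^{\psi'}$.
\item[(B)] If a vector in a multiple of the representation $D_1$ induces on $\mathcal B$ the product state given by $\psi$, then $\psi\sim\psi^i$ for some $i$.
\end{itemize}

Define
\[
E[D]_t=E_t\oplus\bigoplus_{n\ge1}\int^\oplus_{0<\tau_1<\dots<\tau_n<t}E_{\tau_1}\otimes D_{\tau_2-\tau_1}\otimes\dots\otimes D_{t-\tau_n}\,d\tau_1\dots d\tau_n .
\]
The points $\tau_i$ are called \emph{marks}. Multiplication is concatenation, in which the last factor of the left vector absorbs the first factor of the right vector. It is associative and identifies $E[D]_s\otimes E[D]_t$ with $E[D]_{s+t}$. The Borel sections are those represented by jointly Borel functions of $t$ and the marks, and multiplication is Borel by Fubini's theorem. Thus $E[D]$ is an Arveson system containing $E$. Its \emph{one-mark part} is $\int_0^tE_\tau\otimes D_{t-\tau}\,d\tau$. For $\tau<t-1$ the algebra $\mathcal B$ acts on the fibre $E_\tau\otimes D_{t-\tau}$ as a multiple of $D_1$.

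\begin{lemma}\label{marks}
(a) A $\theta$-map $R:D\to D$ extends $\theta$ to an automorphism of $E[D]$, acting on the fibres as $\theta_{\tau_1}\otimes R_{\tau_2-\tau_1}\otimes\dots\otimes R_{t-\tau_n}$.

(b) If no $\psi^i$ is equivalent to $(u_{2^{-k}})_k$ for a normalized unit $u$ of $E$, then every unit of $E[D]$ lies in $E$.

(c) Let $\Theta$ be an automorphism of $E[D]$ with $\Theta E=E$, and let $\theta=\Theta|_E$. Then $\Theta_t$ is decomposable with respect to the marks, and each $\theta\psi^i$ is equivalent to some $\psi^{i'}$.
\end{lemma}

\begin{proof}
Part (a) follows from the definitions.

(b) Let $v$ be a unit, and let $v^0$ and $v^1$ be its components with no mark and with one mark. The family $v^0$ is multiplicative. If it vanished for one $t$, it would vanish for all $t$, and $v_t=v_{t/n}^{\otimes n}$ would have at least $n$ marks for every $n$. So $v^0$ is a unit of $E$; let $u$ be its normalization.

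Suppose that $v\ne v^0$. Every nonempty set of marks meets some rational interval in exactly one point, so $v^1_s\ne0$ for some $s$. Put $t=s+1$. Then $v^1_t(\tau)\ne0$ for a set of $\tau<t-1$ of positive measure. For almost all $\tau$ we have $v^1_t(\tau)=v^1_b(\tau)\otimes v^0_{t-b}$ for all rational $b\in(\tau,t)$. So $v^1_t(\tau)$, once normalized, induces on $\mathcal B$ the product state given by $(u_{2^{-k}})$. This contradicts (B).

(c) The operator $\Theta_t$ commutes with the projections onto the subspaces $E[D]_a\otimes E_{b-a}\otimes E[D]_{t-b}$. These are the indicators of the events `no mark in $(a,b)$', and they generate all functions of the set of marks. So $\Theta_t$ is decomposable. On the one-mark part, for almost all $\tau$ and all rational $a,b$ with $0<a<\tau<b<t$,
\begin{equation}\label{fibre}
\Theta_t(\tau)=\theta_a\otimes\Theta_{b-a}(\tau-a)\otimes\theta_{t-b}.
\end{equation}
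Take such a $\tau$ with $\tau<t-1$. Then $\Theta_t(\tau)$ carries a vector inducing the product state $\psi^i$ to a vector inducing the product state $\theta\psi^i$. Apply (B).
\end{proof}

\section{Main result}\label{s6}

\begin{theorem}\label{main}
Let $1\le N<\infty$. A group $G$ of motions of $\C^N$ equals $G(E)$ for some Arveson system $E$ of type $II_N$ if and only if $G$ is Polishable.
\end{theorem}

Necessity is Lemma \ref{polish}. For sufficiency we extend $F$ twice. The first extension adds an auxiliary unitary group to the gauge group. The second extension cuts the resulting symmetry down to the graph of $\rho:\Gamma\to G$. Throughout this section $s_k=2^{-k-1}$.

\begin{lemma}\label{first}
Let $L\ne0$ be a separable Hilbert space. There are an Arveson system $E'$ with classical part $F$ and isometries $J_k:F_{s_k}\otimes L\to E'_{2^{-k}}\ominus F_{2^{-k}}$ with the following property. Say that an automorphism $\theta$ of $E'$ is \emph{of kind} $(m,V)\in M\times U(L)$ if its motion is $m$ and
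\[
\bigl(\theta_{2^{-k}}J_k\Psi_k\bigr)_k\sim\bigl(J_k(\theta^m_{s_k}\otimes V)\Psi_k\bigr)_k
\]
for all sequences of unit vectors $\Psi_k$. Then every automorphism is of some kind, and every kind occurs.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_N$ be an orthonormal basis of $K$, and let $f_1,\dots,f_N$ be orthonormal in $L_2(0,2^{-k})$. Let $\varphi_k\in F_{2^{-k}}$ be the normalized $N$-particle vector $\det\bigl(a^*(f_i\otimes e_{i'})\bigr)_{i,i'}\,o_{2^{-k}}$. Then $\Exp(U)\varphi_k=(\det U)\varphi_k$. So for $m=(z\mapsto Uz+\xi)$,
\begin{equation}\label{det}
\|(\det U)^{-1}\theta^m_{2^{-k}}\varphi_k-\varphi_k\|\le2\sqrt{N+1}\,|\xi|\,2^{-k/2}.
\end{equation}
Hence $\bigotimes_k(\det U)^{-1}\theta^m_{2^{-k}}$ converges and defines a $\theta^m$-map $R^m$ of $D^\varphi$.

Put $E'=F[D^\varphi\otimes L]$. Since $\varphi_k\perp o_{2^{-k}}$, it follows from \eqref{vac} that $\varphi$ is not equivalent to the sequence given by any normalized unit. By Lemma \ref{marks}(b), the classical part of $E'$ is $F$. By Lemma \ref{marks}(a), $R^m\otimes V$ defines an automorphism $\theta^{m,V}$ of $E'$.

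Let $s=s_k$ and $d=\dots\otimes\varphi_{k+4}\otimes\varphi_{k+3}\in D^\varphi_{s/2}$. Define a unit vector $\chi_k\in\int_0^sF_\tau\otimes D^\varphi_{s-\tau}\,d\tau$ by
\[
\chi_k(\tau)=(2/s)^{1/2}\,o_\tau\otimes d\otimes o_{s/2-\tau}\quad\text{for }\tau<s/2,
\]
and $\chi_k(\tau)=0$ otherwise. By \eqref{det} and the bound $\|\theta^m_to_t-o_t\|\le|\xi|\sqrt t$, the operator $\int\theta^m_\tau\otimes R^m_{s-\tau}\,d\tau$ moves $\chi_k$ by $O(2^{-k/2})$, up to a phase. Set $J_k(f\otimes\zeta)=f\otimes(\chi_k\otimes\zeta)\in F_s\otimes E'_s$. Then $\theta^{m,V}$ is of kind $(m,V)$.

Now let $\theta$ be any automorphism of $E'$. It suffices to show that, on $F$ and on the one-mark part, $\theta$ agrees with some $e^{i\lambda t}\theta^{m,V}$. Composing with the inverse of a suitable $e^{i\lambda t}\theta^{m,1}$, we may assume that $\theta$ is the identity on $F$. By \eqref{fibre}, $\theta_t(\tau)$ commutes with all operators on the Fock spaces of $(0,a)$ and $(b,t)$, for rational $a<\tau<b$. These operators together act irreducibly on $F_\tau\otimes D^\varphi_{t-\tau}$. So $\theta_t(\tau)=1\otimes V_t(\tau)$ with $V_t(\tau)\in U(L)$. Multiplicativity gives, for all $s,t$ and almost all $\tau<t$,
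\[
V_{t+s}(\tau)=V_t(\tau)=V_{s+t}(s+\tau).
\]
Hence $V_t(\tau)$ is almost everywhere equal to a single operator $V$.
\end{proof}

Next we need vectors that compare two motions. Identify $F_s\otimes\overline{F_s}$ with the Hilbert--Schmidt operators on $F_s$.

\begin{lemma}\label{compare}
There are unit vectors $A_s\in F_s\otimes\overline{F_s}$, $0<s<1$, such that for each $m=(z\mapsto Uz+\xi)$:

(a) $\dist^2\bigl(\theta^m_sA_s(\theta^m_s)^*,A_s\bigr)\le2s|\xi|^2$;

(b) if $m\ne1$, then $\liminf_{s\to0}\dist(\theta^m_sA_s,A_s)>0$.
\end{lemma}

\begin{proof}
The Fock space over the constant functions is a subspace of $F_s$ on which $\theta^m_s$ acts as $W(\sqrt s\,\xi)\Exp(U)$. Let $\mathcal N$ be its number operator, and put $q=1-s$. Define $A_s=s^{N/2}q^{\mathcal N/2}$ on this subspace and $A_s=0$ on its complement. For one degree of freedom and $|z|<1$, the generating function of the Laguerre polynomials gives
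\[
\tr\bigl(z^{\mathcal N}W(\eta)\bigr)=\frac1{1-z}\exp\Bigl(-\frac12\,\frac{1+z}{1-z}\,|\eta|^2\Bigr).
\]
The operator $A_s$ commutes with $\Exp(U)$. So this identity and the Plancherel formula for the Weyl transform give
\[
\ip{\theta^m_sA_s(\theta^m_s)^*}{A_s}=\exp\Bigl(-\frac{1-\sqrt q}{1+\sqrt q}\,s|\xi|^2\Bigr),
\]
which proves (a). Now diagonalize $U$, with eigenvalues $U_i$, and let $\xi_i$ be the coordinates of $\xi$. Then
\[
|\ip{\theta^m_sA_s}{A_s}|=\prod_{i=1}^N\frac s{|1-qU_i|}\exp\Bigl(-\frac s2|\xi_i|^2\operatorname{Re}\frac{1+qU_i}{1-qU_i}\Bigr).
\]
As $s\to0$, this tends to $0$ if $U\ne1$ and to $e^{-|\xi|^2}$ if $U=1$.
\end{proof}

Fix a Polishable group $G\subset M$. By continuity we can choose $1\ge\delta_k\downarrow0$ so that
\begin{equation}\label{delta}
\dist(A_{s_k}\theta^h_{s_k},A_{s_k})\le2^{-k}\quad\text{whenever }h\in M,\ \|h-1\|\le k\delta_k .
\end{equation}
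Take $\rho:\Gamma\to G$ from Lemma \ref{rate}. As $\Phi$ is free, $x\mapsto\theta^{\rho(x)}$ defines a homomorphism $\tilde\rho$ from $\Phi$ to the gauge group of $F$.

Let $(\pi,L)$ be the direct sum of the following continuous unitary representations of $\Lambda$:
\begin{itemize}
\item the permutation representation on $\ell_2(S)$, with basis $(\eps_p)_{p\in S}$;
\item for each $x\in X$, the representation with a cyclic unit vector $\omega_x$ such that $\ip{\pi(\gamma)\omega_x}{\omega_x}=\exp(-2^{-j(x)}\ell_x(\gamma))$;
\item for each even $k$, the conjugate of $\gamma\mapsto\tilde\rho(\kappa_k\gamma)_{s_k}$, acting on $\overline{F_{s_k}}$.
\end{itemize}
In each summand the vectors with open stabilizer are dense. Choose a dense sequence $\zeta_1,\zeta_2,\dots$ in the unit sphere of $L$, consisting of such vectors and containing every $\eps_p$.

Define $\Psi_k\in F_{s_k}\otimes L$ as follows. For even $k$ put $\Psi_k=A_{s_k}$. For odd $k$ put $\Psi_k=o_{s_k}\otimes\omega_{x(k)}$, where $x(1),x(3),\dots$ enumerates $X$.

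\begin{lemma}\label{graph}
Let $m\in M$ and $\gamma\in\Lambda$. Then $\bigl((\theta^m_{s_k}\otimes\pi(\gamma))\Psi_k\bigr)_k\sim(\Psi_k)_k$ if and only if $\gamma\in\Gamma$ and $m=\rho(\gamma)$.
\end{lemma}

\begin{proof}
By \eqref{vac}, the sum of $\dist^2$ over odd $k$ converges if and only if $\sum_x\bigl(1-\exp(-2^{-j(x)}\ell_x(\gamma))\bigr)<\infty$, that is, $\gamma\in\Gamma$. Assume this, and put $g=\rho(\gamma)$ and $g_k=\rho(\kappa_k\gamma)$.

Consider even $k$, and drop the subscript $s_k$. The $k$th vector is $\theta^mA(\theta^{g_k})^*$, up to a phase. By Lemma \ref{rate}, $\|g_k^{-1}g-1\|\le k\delta_k$ for large $k$. So \eqref{delta} and Lemma \ref{compare}(a) give
\[
\bigl(\theta^mA(\theta^{g_k})^*\bigr)_k\sim\bigl(\theta^mA(\theta^g)^*\bigr)_k\sim\bigl(\theta^{mg^{-1}}A\bigr)_k .
\]
By Lemma \ref{compare}(b), the last sequence is equivalent to $(A)_k$ exactly when $m=g$.
\end{proof}

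Take $E'$ and $J_k$ from Lemma \ref{first}, for this $L$. We introduce families of sequences in $E'$. Family $0$ consists of the single sequence $(J_k\Psi_k)_k$. For $r\ge1$, family $r$ consists of the sequences $\psi^{r,\beta}$, $\beta\in\Lambda$, where
\[
\psi^{r,\beta}_k=\begin{cases}o_{2^{-k}}&\text{if }k\equiv0\pmod{r+1},\\ J_k(o_{s_k}\otimes\pi(\beta)\zeta_i)&\text{if }k\equiv i\pmod{r+1},\ 1\le i\le r.\end{cases}
\]
Each family is countable, because the stabilizers of the $\zeta_i$ are open. Let $D$ be the direct sum of the fields $D^\psi$, with one $\psi$ from each equivalence class occurring in these families. Put
\[
E''=E'[D].
\]
Each of our sequences has infinitely many terms orthogonal to $F$. By Lemma \ref{marks}(b), the classical part of $E''$ is $F$. So $E''$ is of type $II_N$.

\begin{lemma}\label{invariant}
Every automorphism of $E''$ maps $E'$ onto itself.
\end{lemma}

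\begin{proof}
For an interval $I\subset(0,t)$ let $P_I$ be the projection in $E''_t$ onto the vectors whose factor over $I$ lies in $F_{|I|}$. These projections commute with each other and with all automorphisms. Let $\nu_n=\sum_I(1-P_I)$, summed over the partition of $(0,t)$ into $2^n$ equal intervals. The operators $\nu_n$ increase with $n$. It suffices to show that
\[
Q=\lim_{l\to\infty}\lim_{n\to\infty}\One_{\{\nu_n\le l\}}
\]
is the projection onto $E'_t$.

On $E'_t$, the operator $\nu_n$ is at most the number of marks of the first extension. So $Q=1$ there. Now consider a fibre with a mark $\tau$ of the second extension. It is spanned by vectors that have the factors $\psi_k$ on the cells $\tau+I_k$ for all large $k$, where $\psi$ is one of our sequences. Such a vector is annihilated by $P_{\tau+I_k}$ for infinitely many $k$. Choose $l+1$ pairwise nonadjacent cells of this kind. For large $n$ they meet disjoint sets of intervals of the partition, and so $\nu_n\ge l+1$ on this vector. Hence $Q=0$ on the fibre.
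\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show that $G(E'')=G$.

Let $m\in G$, and choose $\gamma\in\Gamma$ with $\rho(\gamma)=m$. Let $\theta$ be an automorphism of $E'$ of kind $(m,\pi(\gamma))$. By Lemma \ref{graph}, it fixes the class of family $0$. By \eqref{vac}, $\theta\psi^{r,\beta}\sim\psi^{r,\gamma\beta}$. So $\theta$ permutes the classes that make up $D$. By (A) there is a $\theta$-map of $D$, and by Lemma \ref{marks}(a), $\theta$ extends to $E''$. Thus $m\in G(E'')$.

Conversely, take an automorphism of $E''$. By Lemmas \ref{invariant} and \ref{first}, it restricts to an automorphism $\theta$ of $E'$, of some kind $(m,V)$. Its inverse is then of kind $(m^{-1},V^{-1})$. By Lemma \ref{marks}(c), $\theta$ and $\theta^{-1}$ send each of our sequences to a sequence equivalent to one of ours. They cannot change the family. Indeed, they preserve $F$ and its orthogonal complement, and for two different families the sets $\{k:\psi_k\in F\}$ differ in infinitely many places.

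Hence for each $r$ there is $\beta_r\in\Lambda$ with $\theta\psi^{r,1}\sim\psi^{r,\beta_r}$. Each of $\zeta_1,\dots,\zeta_r$ occurs infinitely often in $\psi^{r,1}$, so
\begin{equation}\label{phases}
V\zeta_i\in\T\,\pi(\beta_r)\zeta_i\quad\text{for }i\le r .
\end{equation}
Taking $\zeta_i=\eps_p$, we see that $\beta_rp$ is eventually equal to a point $\gamma p$, and that $V\eps_p\in\T\eps_{\gamma p}$. The same reasoning applies to $V^{-1}$, so $\gamma$ is a permutation of $S$. Thus $\gamma\in\Lambda$ and $\beta_r\to\gamma$.

Letting $r\to\infty$ in \eqref{phases}, we find that every $\zeta_i$ is an eigenvector of $\pi(\gamma)^{-1}V$. By density, so is every nonzero vector. Therefore $V$ is a scalar multiple of $\pi(\gamma)$. Finally, $\theta$ fixes the class of family $0$. Lemma \ref{graph} gives $\gamma\in\Gamma$ and $m=\rho(\gamma)\in G$.
\end{proof}

\section{Infinite index}\label{s7}

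The rotations about $0$ form a closed subgroup $U(K)$ of $M$. The following theorem therefore shows that the assumption $N<\infty$ cannot be removed from Theorem \ref{main}.

\begin{theorem}\label{infinite}
If $E$ is of type $II_\infty$ and $G(E)\supset U(K)$, then $G(E)=M$.
\end{theorem}

\begin{proof}
We must extend the shift by $\xi=ce_1$, where $c>0$ and $(e_n)$ is an arbitrary orthonormal basis of $K$. For a finite partition $\mathcal P$ of $(0,t)$ into intervals, and for $z\in K$, put
\[
Z_{\mathcal P}(z)=\bigotimes_{I\in\mathcal P}(\theta^z_{|I|}\oplus1),
\]
where $1$ acts on $E_{|I|}\ominus F_{|I|}$. It suffices to prove that $Z_{\mathcal P}(\xi)$ converges strongly as the mesh tends to $0$. The same then holds for the inverses $Z_{\mathcal P}(-\xi)$, so the limits are unitary. They are multiplicative, they are Borel in $t$ (use equal partitions), and they extend $\theta^\xi$.

Fix a unit vector $v\in E_t$, and define $P_I$ as in Lemma \ref{invariant}. First we check that
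\begin{equation}\label{mesh}
\sup_{|I|\le h}\|(1-P_I)v\|\to0\quad\text{as }h\to0 .
\end{equation}
In the setting of Lemma \ref{polish}, $P_{(a,a+h)}\otimes1=\alpha_a(p_h)$ for a projection $p_h$. This projection dominates the range projection of the isometry $H\to H$ given by $o_h$, so $p_h\to1$ strongly. For a normal state $\omega$, the states $\omega\circ\alpha_a$, $0\le a\le t$, form a norm compact set. This gives \eqref{mesh}.

Let $\mathcal P'$ refine $\mathcal P$, and put $\Delta(z)=Z_{\mathcal P}(z)^{-1}Z_{\mathcal P'}(z)$. On a joint eigenspace of the projections $P_{I'}$, $I'\in\mathcal P'$, this operator equals $W(z\One_Y)$. Here $Y$ is the union of those $I'\in\mathcal P'$ with $P_{I'}=1$ that lie in some $I\in\mathcal P$ with $P_I=0$. As $n\to\infty$, the operators $W(\lambda e_n\One_Y)$ tend weakly to $\exp(-\lambda^2|Y|/2)$. Hence, for $\lambda>0$,
\begin{equation}\label{weak}
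\lim_{n\to\infty}\|\Delta(\lambda e_n)v-v\|^2\le\lambda^2b_{\mathcal P}^2,\qquad b_{\mathcal P}^2=\sum_{I\in\mathcal P}|I|\,\|(1-P_I)v\|^2 .
\end{equation}
By \eqref{mesh}, $b_{\mathcal P}\to0$ as the mesh tends to $0$.

Let $\eps>0$. Apply the open mapping theorem to the preimage of $U(K)$ in the Polish gauge group. It gives a neighbourhood $O$ of $1$ in $U(K)$ such that each $U\in O$ is the motion of an automorphism $\theta$ with $\|\theta_tv-v\|<\eps$. Since $\theta_t\Delta(z)\theta_t^{-1}=\Delta(Uz)$, we get
\begin{equation}\label{move}
\|\Delta(Uz)v-v\|\le2\eps+\|\Delta(z)v-v\|\quad\text{for }U\in O .
\end{equation}
Choose $n_0$ large and then $\eta>0$ small, and put $f_\pm=\eta e_1\pm\sqrt{1-\eta^2}\,e_{n_0}$. For every $n\ge n_0$, each of $f_\pm$ is the image of $e_n$ under an element of $O$. To see this, first send $e_n$ to $\pm e_{n_0}$ by a unitary fixing $e_1,\dots,e_{n_0-1}$, and then rotate slightly in the plane of $e_1$ and $e_{n_0}$.

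With $\lambda=c/(2\eta)$ we have $\xi=\lambda f_++\lambda f_-$. As $\ip{f_+}{f_-}$ is real, $\Delta(\xi)=\Delta(\lambda f_+)\Delta(\lambda f_-)$. Now \eqref{weak} and \eqref{move} give
\[
\|Z_{\mathcal P'}(\xi)v-Z_{\mathcal P}(\xi)v\|\le4\eps+2\lambda b_{\mathcal P},
\]
where $\lambda$ does not depend on $\mathcal P$ or $\mathcal P'$. Any two partitions have a common refinement, so the convergence follows.
\end{proof}

\end{document}
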